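\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CI}{{\mathcal C}^\infty}
\newcommand{\CIc}{{\mathcal C}^\infty_{\rm c}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\defeq}{\stackrel{\rm def}{=}}
\newcommand{\one}{{\mathbf 1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Semiclassical measures in nonpositive curvature]
{Full support of semiclassical measures on nonpositively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected $\CI$ surface without boundary, with Gauss curvature $K$, and let $P=-h^2\Delta_g-1$. We consider sequences $h\to0$, $u=u(h)$, such that
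\begin{equation}\label{eq:qm}
\|u\|_{L^2}=1\,,\qquad \|Pu\|_{L^2}=o\left(\frac{h}{\log(1/h)}\right).
\end{equation}
Normalized eigenfunctions are the main example. Along a subsequence,
\[
\langle \Op(b)u,u\rangle\longrightarrow\int b\,d\mu\,,\qquad b\in\CIc(T^*M)\,,
\]
where $\mu$ is a probability measure on $S^*M$, invariant under the geodesic flow $\varphi^t$. It is called a {\em semiclassical measure}: see \cite[Chapter 5]{Zw} and the recent survey \cite{No}.

When $K<0$, every such measure satisfies
\begin{equation}\label{eq:full}
\supp\mu=S^*M\,.
\end{equation}
This was proved by Dyatlov and Jin \cite{DJ} in constant curvature, and by Dyatlov, Jin and Nonnenmacher \cite{DJN} for all surfaces with Anosov geodesic flows. Both proofs rest on the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}.

When we only assume $K\leq0$, \eqref{eq:full} can fail. If $M$ contains a flat cylinder, with coordinates $(y,\theta)$, then the functions $\chi(y)e^{i\theta/h}$ satisfy \eqref{eq:qm} and stay inside it. See \cite{Do} for this example and \cite{Ha} for its consequences for true eigenfunctions. We call a geodesic {\em flat} if $K$ vanishes along all of it, and put
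\[
\Sing\defeq\{\rho\in S^*M\;:\;K(\pi\varphi^t\rho)=0\ \text{ for all }t\in\RR\}\,,
\]
where $\pi$ is the projection to $M$. The main result (Theorem \ref{t:3}) says that flat geodesics are the only obstruction to \eqref{eq:full}.

To our knowledge, the best earlier result valid for all semiclassical measures in this setting is the entropy bound of Rivi\`ere \cite{Ri}. It extends the work of Anantharaman \cite{An} and Anantharaman--Nonnenmacher \cite{AN}, and states that the entropy of $\mu$ is at least half of its average positive Lyapunov exponent. That allows $\mu$ to live on a horseshoe, or to be shared between a horseshoe and a flat cylinder. Ergodicity of the Liouville measure, the subject of the recent preprint \cite{RRW}, gives information only along subsequences of density one. The applications of the fractal uncertainty principle which we know of, including the spectral gaps of \cite{Va},\cite{Ta} and the higher dimensional results of \cite{Co},\cite{KM}, use uniform hyperbolicity. Here there is none: the expansion can pause for arbitrarily long times, distortion is unbounded, and the set of orbits avoiding a given open set need not be porous.

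We first state two consequences of the main result. The first says that any open set controls the mass of an eigenfunction on the curved part of the surface.

\begin{thm}\label{t:1}
Suppose that $K\leq0$ and that $U\subset M$ is open and nonempty. For any $\varepsilon>0$ there exists $C$ such that every eigenfunction $u$ of $\Delta_g$ satisfies
\[
\|Ku\|_{L^2(M)}\leq\varepsilon\|u\|_{L^2(M)}+C\|u\|_{L^2(U)}\,.
\]
\end{thm}

The second identifies, up to boundary cases, the sets for which the estimate of \cite{DJN} survives.

\begin{thm}\label{t:2}
Suppose that $K\leq0$ and that $U\subset M$ is open and nonempty. If every flat geodesic enters $U$, then there exist $C$ and $h_0$ such that
\begin{equation}\label{eq:ctrl}
\|u\|_{L^2(M)}\leq C\|u\|_{L^2(U)}+C\,\frac{\log(1/h)}{h}\|Pu\|_{L^2(M)}
\end{equation}
for $u\in H^2(M)$ and $0<h<h_0$. If some flat geodesic stays at a positive distance from $U$, there are no such constants.
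\end{thm}

Estimates of the form \eqref{eq:ctrl} are the standard input for the control of the Schr\"odinger equation \cite{BZ}. In the first case of Theorem \ref{t:2} the orbits avoiding $U$ form a uniformly hyperbolic set, and the methods of \cite{Va},\cite{Ta} may well apply. That is not so in Theorem \ref{t:1}, or in the following statement.

\begin{thm}\label{t:3}
Suppose that $K\leq0$ and that $\mu$ is the semiclassical measure of a sequence satisfying \eqref{eq:qm}. Then
\[
\text{either}\quad\supp\mu\subset\Sing\qquad\text{or}\quad\supp\mu=S^*M\,.
\]
\end{thm}

In particular, a semiclassical measure of positive entropy has full support. If $g$ is real analytic and not flat, then $K^{-1}(0)$ is a finite union of points and analytic arcs, so that $\Sing$ consists of finitely many closed orbits. In that case $\mu$ either is carried by those orbits or charges every open set.

We do not decide whether true eigenfunctions can concentrate entirely on $\Sing$, and our constants are not effective. When $K<0$ the argument gives a new proof of \eqref{eq:full}, independent of \cite{BD}. It does not cover the Anosov surfaces with some positive curvature which are allowed in \cite{DJN}.

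\section{Outline of the proof}

The method comes from the proof of fractal upper bounds for resonances by Sj\"ostrand and Zworski \cite{SZ}. They use the escape function
\[
\log(\epsilon+\varphi_-)-\log(\epsilon+\varphi_+)\,,\qquad\epsilon=h/\tilde h\,,
\]
where $\varphi_\pm$ behave like squared distances to the outgoing and incoming sets. This function has size $\log(1/h)$ and varies on the scale $\sqrt\epsilon$. That is the borderline class of symbols, but commutators with the smooth operator $P$ are still given by Poisson brackets. Positivity of the bracket reduces the problem to phase space cells of size $\sqrt\epsilon$, with almost no demands on the regularity of the invariant foliations. In \cite{SZ} the parameter $\tilde h$ is small and the cells are counted. We regularize at $\epsilon\simeq h$ and show that the cells cannot hold the state.

Suppose that $\mu$ vanishes on an open set $\Omega$, which we call the hole. In place of $\varphi_\pm$ we use a {\em clock} $\sigma_t(\rho)$, which measures the expansion along the orbit of $\rho$ up to time $t$. Our escape function is, roughly,
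\[
G(\rho)=\int_0^{\tau(\rho)}a(\varphi^t\rho)\,dt\,,\qquad
\sigma_{\tau(\rho)}(\rho)=h^{-\frac12}\,,
\]
with $\tau$ truncated at a large multiple of $\log(1/h)$. Measuring time by expansion goes back to Rivi\`ere \cite{Ri}. We find that
\[
H_pG\simeq-a+W_+\,\frac{\sigma_\tau}{\dot\sigma_\tau}\;a\circ\varphi^{\tau}\,,
\]
where $W_+\geq0$ is the curvature of the stable horocycle. The expectation of $H_pG$ in the state $u$ tends to zero, and we use this in two ways.
\begin{itemize}
\item With $a$ supported in $\Omega$, it shows that the state avoids the preimages of the hole which have width $h^{\frac12}$.
\item With $a=1$, it shows that $\sigma_\tau/\dot\sigma_\tau$ is bounded on most of the part of the state where $W_+>0$. This replaces uniform hyperbolicity, and guarantees that such preimages are present nearby.
\end{itemize}

The same holds for negative times. In a small phase space ball over the region $K<0$, the forward and backward preimages are strips in two conjugate variables. We obtain a function of one variable which nearly vanishes on many intervals, and whose Fourier transform nearly vanishes on intervals of many different lengths. A quantitative form of Beurling's gap theorem shows that it is small. Hence $\mu$ gives no mass to the region $K<0$.

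\section{Preliminaries}

From now on $K\leq0$. Passing to a double cover, we assume that $M$ is oriented.

\subsection{Jacobi fields}
Let $p=|\xi|_g$ and $\varphi^t=\exp tH_p$. Functions on $S^*M$ are extended to $T^*M\setminus0$ by homogeneity of degree zero. Let $R_\theta$ be the rotation of the fibres, $V$ its generator, and $H_p,H,V$ the usual frame on $S^*M$. The differential $d\varphi^t(\rho)$ maps
\[
v=\alpha H_p+j_0H+j_1V\quad\text{to}\quad\alpha H_p+j(t)H+\dot j(t)V\,,
\]
where
\[
\ddot j+K_tj=0\,,\quad j(0)=j_0\,,\quad\dot j(0)=j_1\,,\qquad K_t\defeq K\circ\pi\circ\varphi^t\,.
\]
Let $I_t(\rho)$ and $J_t(\rho)$ be the solutions with data $(1,0)$ and $(0,1)$. We put
\[
\Lambda_t\defeq1+J_t\,,\qquad W_+\defeq\lim_{t\to\infty}I_t/J_t\,,\qquad
x_\rho(v)\defeq j_1+W_+(\rho)j_0\,.
\]
The linear form $x_\rho$ is extended to $T_\rho(T^*M)$ using the projection to $S^*M$. Below, $\partial^\alpha$ denotes any product of $|\alpha|$ of the frame fields.

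\begin{lem}\label{l:jac}
The function $W_+$ is continuous and nonnegative, and it is positive where $K<0$. For $t>0$, $f\in\CI(S^*M)$ and $v\in T_\rho S^*M$ we have
\begin{gather}
0\leq I_t/J_t-W_+\leq t/J_t^2\leq1/t\,,\label{eq:W}\\
|d\varphi^tv|\leq C(|v|+|x_\rho(v)|\Lambda_t)\,,\label{eq:dphi}\\
|\partial^\alpha(f\circ\varphi^t)|+\Lambda_t^{-1}\big(|\partial^\alpha I_t|+|\partial^\alpha J_t|\big)
\leq C_\alpha(1+t)^{C_\alpha}\Lambda_t^{|\alpha|}\,,\label{eq:der}\\
|vI_t|+|vJ_t|\leq C(1+t)^2\Lambda_t\big(|v|+|x_\rho(v)|\Lambda_t\big)\,,\label{eq:dir}\\
|VJ_t|\leq CJ_t\int_0^t(t-\tau)J_\tau\,d\tau\,.\label{eq:VJ}
\end{gather}
\end{lem}

\begin{proof}
Since $K\leq0$, the functions $I$ and $J$ are convex and nondecreasing, with $I\geq1$, $J_t\geq t$ and $\dot J_t\geq\max(1,J_t/t)$. The Wronskian identity gives $\partial_t(I/J)=-J^{-2}$, and convexity gives $\int_t^\infty J^{-2}\leq(J_t\dot J_t)^{-1}$. This proves \eqref{eq:W}, and hence the continuity of $W_+$.

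The solution $S=I-W_+J=J\int_t^\infty J^{-2}$ takes values in $[0,1]$ and is convex, so that $-W_+\leq\dot S\leq0$. If $K_0<0$ then $\ddot S(0)>0$, which forces $W_+>0$. Comparison with constant curvature gives $\dot J_t\leq C\Lambda_t$. Writing $j=j_0S+x_\rho(v)J$ we obtain \eqref{eq:dphi}.

For $0\leq\tau\leq t$,
\begin{equation}\label{eq:coc}
J_t=J_\tau\,(I_{t-\tau}\circ\varphi^\tau)+\dot J_\tau\,(J_{t-\tau}\circ\varphi^\tau)\,,
\end{equation}
and all terms are nonnegative. Therefore
\begin{equation}\label{eq:mult}
\Lambda_\tau\,(\Lambda_{t-\tau}\circ\varphi^\tau)\leq(2+t)\Lambda_t\,.
\end{equation}
For $j=I,J$, differentiation of the Jacobi equation gives
\begin{equation}\label{eq:duh}
vj_t=-\int_0^t(J_{t-\tau}\circ\varphi^\tau)\,(vK_\tau)\,j_\tau\,d\tau\,,
\end{equation}
and \eqref{eq:dir} follows from \eqref{eq:dphi} and \eqref{eq:mult}.

We prove \eqref{eq:der} by induction on $|\alpha|$, together with the same bounds for $\dot I$ and $\dot J$. By the chain rule, $\partial^\alpha(f\circ\varphi^t)$ involves only derivatives of $I,J,\dot I,\dot J$ of order less than $|\alpha|$, and satisfies the stated bound. The function $\partial^\alpha j$ then solves the Jacobi equation with zero data and with a source bounded by $C(1+\tau)^C\Lambda_\tau^{|\alpha|+1}$. Duhamel's formula and \eqref{eq:mult} complete the step.

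Finally, $|VK_\tau|\leq CJ_\tau$, since $K$ is a function on $M$, and
\[
J_{t-\tau}\circ\varphi^\tau=J_\tau J_t\int_\tau^tJ^{-2}\leq(t-\tau)J_t/J_\tau\,.
\]
Inserting this in \eqref{eq:duh} gives \eqref{eq:VJ}.
\end{proof}

\subsection{The clock}
The estimate \eqref{eq:VJ} suggests the definitions
\[
\sigma_t\defeq1+\int_0^t(t-\tau)J_\tau\,d\tau\,,\qquad
w_t\defeq\frac1{\sigma_t}\int_0^t(t-\tau)I_\tau\,d\tau\,.
\]

\begin{lem}\label{l:clock}
We have
\begin{gather}
\Lambda_t\leq C\sigma_t\,,\qquad0\leq\dot\sigma_t\leq C\sigma_t\,,\qquad
\dot\sigma_t^2\leq2J_t\sigma_t\,,\label{eq:sig}\\
(H_p-\partial_t)\sigma_t=-w_t\sigma_t\,,\qquad w_t\geq(1-\sigma_t^{-1})W_+\,.\label{eq:Hsig}
\end{gather}
There exists $c_0\in(0,1]$ such that for $|\theta|\leq c_0/\sigma_t(\rho)$ and $0<\tau\leq t$,
\begin{equation}\label{eq:dist}
\frac{\sigma_t(R_\theta\rho)}{\sigma_t(\rho)}\,,\ \
\frac{J_\tau(R_\theta\rho)}{J_\tau(\rho)}\ \in\ [\tfrac12,2]\,.
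\end{equation}
\end{lem}

\begin{proof}
From $\dot J\leq C\Lambda$ we get $\Lambda_t\leq C\Lambda_{t-1}$, and the first two estimates in \eqref{eq:sig} follow. The third comes from integrating $\partial_\tau\dot\sigma_\tau^2=2J_\tau\dot\sigma_\tau\leq2J_t\dot\sigma_\tau$.

Differentiating \eqref{eq:coc} at $\tau=0$ shows that $H_pJ_t=\dot J_t-I_t$. Together with $I\geq W_+J$ this gives \eqref{eq:Hsig}.

By \eqref{eq:VJ}, $|V\log J_\tau|\leq C\sigma_t$ for $\tau\leq t$. Hence $|V\sigma_t^{-1}|\leq C$, and these two bounds imply \eqref{eq:dist}.
\end{proof}

\subsection{Symbols varying on the scale $h^{\frac12}$}
We write $A\lesssim B$ if $A\leq C(\log(1/h))^CB$. Let $\mathcal S$ be the class of $h$-dependent functions satisfying $|\partial^\alpha b|\lesssim h^{-|\alpha|/2}$ for all $\alpha$, and let $b^w$ be the Weyl quantization on $\RR^2$.

The rescaling $(x,\xi)\mapsto h^{-\frac12}(x,\xi)$ and the Calder\'on--Vaillancourt theorem show that $\|b^w\|\lesssim1$ for $b\in\mathcal S$. If in addition $b$ has fixed compact support and $q$ is an ordinary symbol, then
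\begin{equation}\label{eq:calc}
\|q^wb^w-(qb)^w\|+\|\tfrac ih[q^w,b^w]-(H_qb)^w\|\lesssim h^{\frac12}\,.
\end{equation}
The second bound holds because the terms of order two cancel in a Weyl commutator, and those of order three are $\lesssim h^3h^{-\frac32}$. See \cite[\S3.3]{SZ} and \cite[Chapter 4]{Zw}.

We identify functions with half-densities. Up to a linear map, a change of variables is locally the time one map of a time dependent vector field $Y_t$, and the Lie derivative along $Y_t$ is $\frac ih\langle Y_t,\xi\rangle^w$. Integrating \eqref{eq:calc} in $t$, we see that $b^w$ is coordinate invariant up to errors $\lesssim h^{\frac12}$.

On $M$ we fix finitely many charts and real cutoffs $\chi_j$ supported in them, with $\sum\chi_j^2=1$. We put $\Op(b)=\sum\chi_jb_j^w\chi_j$, where $b_j$ is $b$ written in the $j$th chart and multiplied by a cutoff equal to one over a neighbourhood of $\supp\chi_j$. For $b\in\mathcal S$ with fixed compact support,
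\begin{equation}\label{eq:comm}
\|\tfrac ih[P,\Op(b)]-\Op(H_{p^2}b)\|\lesssim h^{\frac12}\,.
\end{equation}
Indeed, by \eqref{eq:calc} the commutators with the cutoffs contribute the quantizations of $b\,H_{p^2}\chi_j^2$, and these sum to zero by coordinate invariance.

\section{Localization to small balls}\label{s:loc}

The sharp G\aa{}rding inequality gives nothing in the class $\mathcal S$. However, our symbols are locally functions of one linear variable, and this restores positivity. We put
\[
r\defeq h^{\frac25}\,.
\]
We call a function $b\in\mathcal S$ on $S^*M$ a {\em forward symbol} if, in our charts and for any fixed $C$,
\begin{equation}\label{eq:fwd}
|vb(\rho)|\lesssim h^{-\frac7{20}}
\end{equation}
whenever $\frac12\leq p(z)\leq2$, $|\rho-z|\leq Cr$, and $v$ is a unit vector with $x_z(v)=0$.

\begin{lem}\label{l:fwd}
Let $a\in\CI(S^*M)$ and $\Phi\in\CIc([0,\infty))$. Then
\[
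(a\circ\varphi^t)\,\Phi(s\sigma_t)\qquad\text{and}\qquad(a\circ\varphi^t)\,\Phi(s\sigma_t)\,w_t
\]
are forward symbols, uniformly for $0\leq t\lesssim1$ and $h^{\frac12}/\log(1/h)\leq s\leq1$.
\end{lem}

\begin{proof}
On the supports, $\Lambda_t\leq C\sigma_t\lesssim h^{-\frac12}$. By \eqref{eq:der}, the derivatives of order $k\geq1$ of $a\circ\varphi^t$, $\log\sigma_t$ and $w_t$ are $\lesssim\Lambda_t^k$, so our functions lie in $\mathcal S$. By \eqref{eq:dphi} and \eqref{eq:dir}, their derivatives along $v$ are $\lesssim1+|x_\rho(v)|\Lambda_t(\rho)$. This proves \eqref{eq:fwd} if $\Lambda_t(\rho)\leq h^{-\frac14}$.

Otherwise we choose $\tau\leq t$ with $\Lambda_\tau(\rho)=h^{-\frac14}$. By \eqref{eq:der}, $|\partial\Lambda_\tau^{-1}|\lesssim1$, so $\Lambda_\tau$ is comparable to $h^{-\frac14}$ on the ball of radius $Cr$ around $\rho$. On that ball $|\partial(I_\tau/J_\tau)|\lesssim h^{-\frac14}$, and \eqref{eq:W} gives
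\[
|W_+(\rho)-W_+(z)|\lesssim h^{-\frac14}r+h^{\frac12}\lesssim h^{\frac3{20}}\,.
\]
Since $x_z(v)=0$, it follows that $|x_\rho(v)|\Lambda_t\lesssim h^{\frac3{20}-\frac12}=h^{-\frac7{20}}$.
\end{proof}

Choose a real $\vartheta\in\CIc(B_{\RR^4}(0,1))$ with $\int\vartheta^2=1$, and let $Q_z=\vartheta((\bullet-z)/r)^w$. In the $j$th chart, let $Z_j$ be the set of $z$ with $\frac12\leq p(z)\leq2$ lying over a small compact neighbourhood of $\supp\chi_j$. Let $Z$ be the disjoint union of the $Z_j$'s, with the measure $dm=r^{-4}dz$. For $z\in Z_j$ we put
\[
u_z\defeq Q_z\chi_ju\in L^2(\RR^2)\,,
\]
and denote by $\hat x_z$ the Weyl quantization of the affine function $\rho\mapsto x_z(\rho-z)$. For a bounded Borel function $b$ on $S^*M$, we write $b(R_{\hat x_z}z)$ for the function $\theta\mapsto b(R_\theta z)$ of the self-adjoint operator $\hat x_z$.

\begin{prop}\label{p:loc}
We have $\int_Z\|u_z\|^2dm\leq\|u\|^2$. If $b$ is a forward symbol and $\psi\in\CIc((\frac12,2))$, then for $u,u'\in L^2(M)$,
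\begin{equation}\label{eq:loc}
\begin{split}
\langle\Op(\psi(p)b)u,u'\rangle={}&\int_Z\psi(p(z))\,\langle b(R_{\hat x_z}z)u_z,u'_z\rangle\,dm(z)\\
&+\mathcal O(h^{\frac1{50}})\|u\|\|u'\|\,.
\end{split}
\end{equation}
In particular, $\|\Op(\psi(p)b)\|\leq\sup|\psi|\sup|b|+\mathcal O(h^{\frac1{50}})$.
\end{prop}

\begin{proof}
Write $Q_z$ as a superposition of phase space translations and apply Plancherel's formula in $z$. This gives, for any $e\in\mathcal S$,
\[
r^{-4}\int_{\RR^4}Q_z\,e^w\,Q_z\,dz=(e*k)^w\,,
\]
where $k$ is a Schwartz probability density rescaled to the size $h/r=h^{\frac35}$. The case $e=1$ gives the first statement. In general $e*k-e\in h^{\frac1{10}}\mathcal S$. We take $e=(\psi(p)b)_j$. The points $z\notin Z_j$ contribute $\mathcal O(h^\infty)$, since for them the symbol of $Q_z$ is supported away from $\supp\chi_j$ or from $\supp e$.

For $z\in Z_j$ let
\[
e_z(\rho)\defeq\psi(p(z))\,b(R_{x_z(\rho-z)}z)\,.
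\]
As this is a function of one affine form, $e_z^w=\psi(p(z))b(R_{\hat x_z}z)$. If $|\rho-z|\leq3r$ and $\theta=x_z(\rho-z)$, then $\rho$ and $z+\theta V$ differ by a vector in $\ker x_z$, while $z+\theta V=R_\theta z+\mathcal O(r^2)$. Hence
\[
|e(\rho)-e_z(\rho)|\lesssim rh^{-\frac7{20}}+r^2h^{-\frac12}+r\lesssim h^{\frac1{20}}\,.
\]
Let $\tilde\vartheta$ be a cutoff at scale $r$, equal to one on $B(z,2r)$ and supported in $B(z,3r)$. Interpolation of derivatives shows that $\tilde\vartheta(e-e_z)\in h^{\frac1{40}}\mathcal S$. Since $r=h^{\frac12-\frac1{10}}$, the composition formula gives $((1-\tilde\vartheta)(e-e_z))^wQ_z=\mathcal O(h^\infty)$. Integration in $z$ and the Cauchy--Schwarz inequality now yield \eqref{eq:loc}.
\end{proof}

Let $u$ satisfy \eqref{eq:qm} and have the semiclassical measure $\mu$. We fix $\psi\in\CIc((\frac12,2);[0,1])$ equal to one near $1$, and from now on include the factor $\psi(p(z))$ in $dm$. The formula
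\[
\int b\,d\nu_h^+\defeq\int_Z\langle b(R_{\hat x_z}z)u_z,u_z\rangle\,dm(z)
\]
defines a {\em positive} measure on $S^*M$ of mass at most one. Smooth functions independent of $h$ are forward symbols, so $\nu_h^+\to\mu$ weakly.

The symbol of $Q_z$ is supported where $|x_z(\rho-z)|\leq Cr$. Hence $\one_{\{|\hat x_z|\geq2Cr\}}u_z=\mathcal O(h^\infty)$, and this has two consequences. First,
\begin{equation}\label{eq:mu}
\int_Zb(z)\|u_z\|^2dm\longrightarrow\int b\,d\mu\,,\qquad b\in\mathcal C(S^*M)\,.
\end{equation}
Second, as $W_+$ is uniformly continuous, for $\kappa>0$ and Borel sets $E\subset S^*M$ we have
\begin{equation}\label{eq:wt}
\int_{\{W_+(z)>\kappa\}}\|\one_E(R_{\hat x_z}z)u_z\|^2dm
\leq\frac2\kappa\int_EW_+\,d\nu_h^++\mathcal O(h^\infty)\,,
\end{equation}
uniformly in $E$.

\section{The escape function}\label{s:esc}

In this section $T=D_*\log(1/h)$, where $D_*\geq1$ is fixed.

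\begin{prop}\label{p:esc}
Let $a\in\CI(S^*M)$, $a\geq0$. Uniformly for $h^{\frac12}/\log(1/h)\leq s\leq\frac12$,
\begin{equation}\label{eq:esc}
\int W_+\left(\int_0^T(a\circ\varphi^t)\,\one_{[1,2]}(s\sigma_t)\,dt\right)d\nu_h^+
\leq8\int a\,d\mu+o(1)\,.
\end{equation}
\end{prop}

\begin{proof}
Choose nonincreasing functions $\Phi,\chi\in\CIc([0,\infty);[0,1])$ such that $-y\Phi'(y)\geq\frac14$ on $[1,2]$ and $\chi=1$ on $[0,1]$. We define
\[
G\defeq\int_0^\infty(a\circ\varphi^t)\,\Phi(s\sigma_t)\,\chi(t/T)\,dt\,.
\]
Since $H_p(a\circ\varphi^t)=\partial_t(a\circ\varphi^t)$, integration by parts and \eqref{eq:Hsig} give
\[
H_pG=-a\Phi(s)+\int_0^\infty(a\circ\varphi^t)
\Big(-s\sigma_t\Phi'(s\sigma_t)\,w_t\,\chi(t/T)-\frac1T\Phi(s\sigma_t)\chi'(t/T)\Big)dt\,.
\]
Both terms under the integral sign are nonnegative. When $s\sigma_t\geq1$ we have $\sigma_t\geq2$, and hence $w_t\geq W_+/2$. Thus
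\begin{equation}\label{eq:HG}
H_pG\geq-a+\frac18W_+\int_0^T(a\circ\varphi^t)\,\one_{[1,2]}(s\sigma_t)\,dt\,.
\end{equation}

By Lemma \ref{l:fwd}, $G$ and $H_pG$ are forward symbols, and $|G|\leq CT$. By Proposition \ref{p:loc}, the operator $\mathcal G=\Op(\psi(p)G/(2p))$ has norm $\mathcal O(\log(1/h))$. Using \eqref{eq:loc}, \eqref{eq:comm} and \eqref{eq:qm},
\[
\Big|\int H_pG\,d\nu_h^+\Big|\leq\frac1h|\langle[P,\mathcal G]u,u\rangle|+o(1)
\leq\frac2h\|\mathcal G\|\|Pu\|+o(1)=o(1)\,.
\]
It remains to integrate \eqref{eq:HG} against the positive measure $\nu_h^+$.
\end{proof}

We now define two Borel subsets of $S^*M$, both depending on $T$.
\begin{itemize}
\item For $D\geq1$, $N_+(D,s)$ is the set of points for which there is {\em no} $t\leq T-1$ with
\begin{equation}\label{eq:reg}
1\leq s\sigma_t\leq2\,,\qquad\dot\sigma_t\geq\sigma_t/D\,.
\end{equation}
These are the points where hyperbolicity fails at scale $s$.
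\item For $a\in\CI(S^*M;[0,1])$, $E_+(a,s)$ is the set of points for which there exists $t\in[1,T-1]$ with
\[
\tfrac12\leq s\sigma_t\leq4\,,\qquad a\circ\varphi^\tau=1\ \text{ for }|\tau-t|\leq1\,.
\]
These are the preimages of the hole at scale $s$.
\end{itemize}

\begin{prop}\label{p:small}
There is an absolute constant $C_*$ with the following property. If $D\leq D_*$ and $s=Ah^{\frac12}$, with $A\geq1$ fixed, then
\begin{equation}\label{eq:N}
\limsup_{h\to0}\int_{N_+(D,s)}W_+\,d\nu_h^+\leq\frac{C_*}D\,.
\end{equation}
If $\int a\,d\mu=0$, then
\begin{equation}\label{eq:E}
\lim_{h\to0}\int_{E_+(a,s)}W_+\,d\nu_h^+=0\,.
\end{equation}
\end{prop}

\begin{proof}
A point of $N_+(D,s)$ satisfies one of two conditions.

The first is that $s\sigma_{T-1}\geq2$, and $\dot\sigma_t<\sigma_t/D$ whenever $s\sigma_t\in[1,2]$. Then $s\sigma_t$ stays in $[1,2]$ for a time at least $D\log2$. By \eqref{eq:esc} with $a=1$, such points contribute at most $8/(D\log2)+o(1)$.

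The second is that $s\sigma_{T-1}<2$. Since $\sigma_2\geq2$, we then have $2\leq\sigma_t\leq2h^{-\frac12}$ for $2\leq t\leq T-1$. We sum \eqref{eq:esc}, with $a=1$, over the dyadic scales in $[h^{\frac12}/2,\frac12]$. There are at most $\log(1/h)$ of them, so these points contribute at most
\[
(8+o(1))\frac{\log(1/h)}{T-3}\leq\frac8D+o(1)\,.
\]
This proves \eqref{eq:N}.

For a point of $E_+(a,s)$, \eqref{eq:sig} shows that $1/C\leq s\sigma_\tau\leq C$ for $|\tau-t|\leq1$. Hence \eqref{eq:E} follows by summing \eqref{eq:esc} over a bounded number of scales comparable to $s$.
\end{proof}

\section{Existence of holes}\label{s:holes}

In this section $K\not\equiv0$, and $\Omega\subset S^*M$ is open, nonempty and invariant. We use the following classical facts \cite{Eb},\cite{Ba}.
\begin{itemize}
\item Some $v_0\in S^*M$ has a dense forward orbit.
\item On the universal cover $\widetilde M$, the distance between two geodesics is convex, and two distinct geodesics at constant distance bound a flat strip.
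\item The forward endpoint map from $S^*\widetilde M$ to the circle at infinity is continuous and onto.
\end{itemize}

\begin{lem}\label{l:meet}
Let $c$ be a continuous curve in $S^*M$. If the forward endpoint is not constant along a lift of $c$ to $S^*\widetilde M$, then $c$ meets $\Omega$.
\end{lem}

\begin{proof}
The lifts of the orbit of $v_0$ are dense, and so are their endpoints. Hence some point $w$ of $c$ has a lift asymptotic to a lift of $v_0$. The distance from the geodesic of the first lift, at time $t$, to the geodesic of the second is convex and bounded for $t\geq0$. It therefore has a limit $d$.

Suppose that $t_j\to\infty$, $\varphi^{t_j}v_0\to v_*$ and $\varphi^{t_j}w\to w_*$. Then suitable lifts of $v_*$ and $w_*$ define equally oriented geodesics at constant distance $d$. Choosing $v_*$ over a point where $K<0$, we see that $d=0$. Choosing $v_*\in\Omega$, we see that $w_*\in\Omega$. As $\Omega$ is open and invariant, $w\in\Omega$.
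\end{proof}

\begin{prop}\label{p:holes}
For any $D\geq1$ there exist $\nu,s_0>0$ and $a\in\CIc(\Omega;[0,1])$, independent of $T$, with the following property. If $s<s_0$ and $\rho\notin N_+(D,s)$, then each of the intervals $[-s,0]$, $[0,s]$ contains an interval of length $\nu s$ on which $R_\theta\rho\in E_+(a,s)$.
\end{prop}

\begin{proof}
Let $t$ be as in \eqref{eq:reg}, and note that $t\to\infty$ as $s\to0$. Consider the curve
\[
c(y)=\varphi^t(R_{\pm sy}\rho)\,,\qquad0\leq y\leq c_0/2\,,
\]
whose velocity is $\pm s(J_tH+\dot J_tV)$. By \eqref{eq:sig} and \eqref{eq:dist}, at the points $R_{\pm sy}\rho$ we have
\[
\tfrac12\leq s\sigma_t\leq4\,,\qquad\frac1{4D^2}\leq sJ_t\leq C\,,\qquad s\dot J_t\leq C\,.
\]
Moreover $\sigma_t\geq\tau^2J_{t-\tau}/2$ for $0<\tau\leq t$, so the curve $\pi\varphi^{-\tau}c$ has speed at most $8/\tau^2$.

Suppose that the proposition fails. We take $\nu=s_0=1/j$, and $a_j=1$ on compact sets exhausting $\Omega$, and obtain a sequence of such curves $c_j$. They are uniformly Lipschitz, so a subsequence converges uniformly to a curve $c_\infty$. This curve does not meet $\Omega$. Otherwise, for $y$ in a fixed interval and $|\tau|\leq1$, the points $\varphi^\tau c_j(y)$ would lie in a fixed compact subset of $\Omega$, contradicting the choice of $c_j$.

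The velocity of $\pi c_j$ has length at least $1/(4D^2)$ and is normal to the vector $c_j(y)$, with a fixed orientation. Hence $\pi c_\infty$ is not constant. Take two points with different projections on a lift of $c_\infty$. The distance between their geodesics is convex, is positive at time $0$, and is at most $4c_0/\tau^2$ at time $-\tau$. It is therefore unbounded for positive times, and the forward endpoints differ. This contradicts Lemma \ref{l:meet}.
\end{proof}

\section{An uncertainty principle}

Beurling's gap theorem says that a measure with a spectral gap cannot vanish on a system of long intervals: see \cite[Chapter VII]{Ko}. We need a version in $L^2$ which tolerates errors on both sides, as well as exceptional points. Related unique continuation estimates are central in \cite{BD} and \cite{JM}. The proof below combines the logarithmic integral with the cutoffs of Ehrenpreis, for which see \cite[\S1.3]{Ho}.

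We use the unitary Fourier transform and write $\|f\|_A=\|f\|_{L^2(A)}$. For a measurable set $B\subset\RR$ and $R>0$ we put
\[
\beta(\xi)\defeq\int_\RR\frac{\min(d(\xi+\eta,\RR\setminus B),R)}{1+\eta^2}\,d\eta\,.
\]
This function is large when $B$ contains long intervals at many different distances from $\xi$.

\begin{prop}\label{p:up}
For $\nu,\varepsilon\in(0,1)$ and $R>0$ there exist
\[
C_0=C_0(\nu)\,,\qquad L=L(\nu,\varepsilon)\,,\qquad C_1=C_1(\nu,R)
\]
with the following property. Let $A,B,X\subset\RR$ be measurable. Suppose that for every $x\in X$, each of $[x-1,x]$ and $[x,x+1]$ contains an interval of length $\nu$ lying in $A$. Then for all $f\in L^2(\RR)$,
\begin{equation}\label{eq:up}
\|f\|_X^2\leq C_0\|\hat f\|^2_{\{\beta<L\}}+\varepsilon\|f\|^2
+C_1\big(\|f\|_A^2+\|\hat f\|_B^2\big)\,.
\end{equation}
\end{prop}

\begin{proof}
Constants denoted by $C$, $C_2$ or $c$ depend only on $\nu$. Let $\{x_k\}$ be a maximal $\nu/2$-separated subset of $X$. Let $S_k$ be the interval joining the midpoints of the two intervals of $A$ attached to $x_k$, and let $S_k'=S_k+[-\frac\nu2,\frac\nu2]$. The $S_k$'s cover $X$. The intervals $S_k'\subset[x_k-1,x_k+1]$ have bounded overlap, and $S_k'\setminus S_k\subset A$ up to endpoints. We put $g_k=\one_{S_k}f$, so that
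\[
\|f\|_X^2\leq\sum_k\|\hat g_k\|^2\leq C\|f\|^2\,.
\]

\medskip
\noindent{\em Step 1.} We claim that for any measurable $Y\subset\RR$ and any integer $n\geq1$,
\begin{equation}\label{eq:decay}
\sum_k\|\hat g_k\|^2_{\{d(\bullet,Y)\geq C_2n\}}
\leq C\big(e^{-6n}\|f\|^2+\|\hat f\|^2_{\RR\setminus Y}+\|f\|_A^2\big)\,,
\end{equation}
where $C_2=24e^3/\nu$. The point is that we may use a different smooth cutoff for each $n$.

Let $\phi$ be the uniform probability density on $[-\delta,\delta]$, $\delta=\nu/(4n+8)$, and let
\[
\chi_k=\one_{S_k+[-\frac\nu4,\frac\nu4]}*\phi*\cdots*\phi\qquad(n+2\text{ factors }\phi)\,.
\]
Then $0\leq\chi_k\leq1$, $\chi_k=1$ on $S_k$, and $\supp\chi_k\subset S_k'$. After translating $x_k$ to $0$,
\[
|\hat\chi_k(\xi)|+|\hat\chi_k'(\xi)|\leq C|\delta\xi|^{-n-2}\,,\qquad|\delta\xi|\geq1\,.
\]
Take $\zeta\in\CIc((-1,1))$ equal to one on $[-\frac12,\frac12]$, and let $\chi_k^\sharp=(1-\zeta(D_x/C_2n))\chi_k$. On the support of this Fourier multiplier $|\delta\xi|\geq e^3$, and therefore
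\[
|\chi_k^\sharp(x)|\leq Ce^{-3n}(1+|x-x_k|)^{-1}\,.
\]

Now write $f=f_1+f_2$ with $\hat f_1=\one_Y\hat f$, so that
\[
g_k=(\chi_k-\chi_k^\sharp)f_1+\chi_k^\sharp f_1+\chi_kf_2-\chi_k\one_{S_k'\setminus S_k}f\,.
\]
The Fourier transform of the first term vanishes where $d(\bullet,Y)\geq C_2n$. Summing the squared norms of the other three over $k$ gives \eqref{eq:decay}.

\medskip
\noindent{\em Step 2.} There is an even probability density $\varpi\geq c/(1+\eta^2)$ with the following property. If $g\in L^2$ is supported in an interval of length $2$, $w$ is bounded and measurable, and $F\subset\RR$ is measurable, then
\begin{equation}\label{eq:carl}
\|\hat g\|_F^2\leq\exp\big(2-2\inf_F\varpi*w\big)\,\|e^w\hat g\|^2\,.
\end{equation}
To see this we may assume that $\supp g\subset[-1,1]$. Then $\hat g$ is entire and $|\hat g(\lambda)|\leq Ce^{|\operatorname{Im}\lambda|}$, with $C$ depending on $g$. Poisson's inequality gives, for $\xi\in\RR$ and $\lambda\notin\RR$,
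\[
\log|\hat g(\xi+\lambda)|\leq|\operatorname{Im}\lambda|
+\frac1\pi\int\frac{|\operatorname{Im}\lambda|}{|\eta-\lambda|^2}\log|\hat g(\xi+\eta)|\,d\eta\,.
\]
Let $\varpi$ be the average of these Poisson kernels over $|\lambda|=1$. By subharmonicity, $\log|\hat g|\leq1+\varpi*\log|\hat g|$ on $\RR$. Adding and subtracting $w$, and using Jensen's inequality,
\[
|\hat g|^2\leq e^{2-2\varpi*w}\;\varpi*|e^w\hat g|^2\,.
\]
Integration over $F$ gives \eqref{eq:carl}.

\medskip
\noindent{\em Step 3.} We take $w=\min(d(\bullet,\RR\setminus B),R)/C_2$, so that $\varpi*w\geq c\beta$. We apply \eqref{eq:decay}, with $Y=\RR\setminus B$, on the finitely many nonempty sets $\{n\leq w<n+1\}$, $n\geq1$. This gives
\begin{equation}\label{eq:wtd}
\sum_k\|e^w\hat g_k\|^2\leq C\|f\|^2+C(\nu,R)\big(\|\hat f\|_B^2+\|f\|_A^2\big)\,,
\end{equation}
where the first constant does not depend on $R$.

Next we apply \eqref{eq:decay} with $Y=\{\beta\geq L\}$, fixing $n$ so that $Ce^{-6n}\leq\varepsilon/2$. It remains to estimate $\hat g_k$ on $F=\{d(\bullet,Y)<C_2n\}$. From the definition of $\beta$,
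\[
\beta(\xi')\geq\frac{\beta(\xi)}{2(1+|\xi-\xi'|^2)}\,,
\]
and hence $\inf_F\varpi*w\geq cL/n^2$. If $L=L(\nu,\varepsilon)$ is large, \eqref{eq:carl} and \eqref{eq:wtd} give
\[
\sum_k\|\hat g_k\|_F^2\leq\frac\varepsilon2\|f\|^2+C(\nu,R)\big(\|\hat f\|_B^2+\|f\|_A^2\big)\,.
\]
Adding the two estimates proves \eqref{eq:up}.
\end{proof}

\section{Proof of the main result}

\subsection{Time reversal}
Let $\iota(x,\xi)=(x,-\xi)$. This map reverses the flow and commutes with $R_\theta$. Composing with it, we obtain the backward versions of the objects above:
\[
W_-=W_+\circ\iota\,,\qquad y_\rho(v)=j_1-W_-(\rho)j_0\,,\qquad
N_-=\iota N_+\,,\qquad E_-(a,s)=\iota E_+(a\circ\iota,s)\,.
\]
The measure $\nu_h^-$ is defined using the {\em same} functions $u_z$, with $\hat x_z$ replaced by the quantization $\hat y_z$ of $y_z(\bullet-z)$. The results of \S\S\ref{s:loc}--\ref{s:holes} hold for these objects, with the same proofs.

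The forms $x_z$ and $y_z$ vanish on $H_p$ and on the radial field. Those two vectors span the symplectic complement of the plane spanned by $H$ and $V$, and on that plane the symplectic form is $\pm p\,dj_0\wedge dj_1$. Hence the Poisson bracket of the two forms has absolute value
\begin{equation}\label{eq:om}
\omega_z=\frac{W_+(z)+W_-(z)}{p(z)}\,.
\end{equation}

\subsection{Proof of Theorem \ref{t:3}}
Suppose that both alternatives fail. Then $\Omega=S^*M\setminus\supp\mu$ is open, nonempty and invariant. Since $\mu$ is invariant and is not carried by $\Sing$, it charges the set where $K<0$. By Lemma \ref{l:jac} there exists $\kappa>0$ such that
\[
m_0\defeq\mu(\{W_+>\kappa\,,\ W_->\kappa\})>0\,.
\]
Let $Z_\kappa=\{z\in Z:W_\pm(z)>\kappa\}$. By \eqref{eq:mu} and \eqref{eq:om},
\begin{equation}\label{eq:mass}
\liminf_{h\to0}\int_{Z_\kappa}\|u_z\|^2dm\geq m_0\,,\qquad
\kappa\leq\omega_z\leq C\ \text{ on }Z_\kappa\,.
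\end{equation}

We choose the parameters in the following order.
\begin{enumerate}
\item $D_0\geq1$ satisfies $2C_*/(\kappa D_0)\leq m_0/4$, and $\nu_0,a_0$ are given by Proposition \ref{p:holes} for $D=D_0$.
\item $C_0$ and $L$ are given by Proposition \ref{p:up} for $\nu=\nu_0$ and $\varepsilon=m_0/4$.
\item $D_1\geq D_0$ satisfies $4C_0C_*/(\kappa D_1)\leq m_0/4$, and $\nu_1,a_1$ are given by the backward version of Proposition \ref{p:holes} for $D=D_1$. We put $T=D_1\log(1/h)$.
\item $n$ is a large integer, chosen below in terms of $\nu_1$ and $L$, and $R=2^n/\kappa$.
\end{enumerate}
We also put $s_j=2^jh^{\frac12}$, $0\leq j\leq n$.

Fix $z\in Z_\kappa$. By \eqref{eq:om}, there is a unitary operator on $L^2(\RR^2)$, quantizing an affine symplectic map, which transforms
\[
\hat x_z\ \text{ into }\ h^{\frac12}x_1\,,\qquad
\hat y_z\ \text{ into }\ \pm h^{\frac12}\omega_zD_{x_1}\,.
\]
For $x,\xi\in\RR$ we write $\rho_+(x)=R_{h^{1/2}x}z$ and $\rho_-(\xi)=R_{\pm h^{1/2}\omega_z\xi}z$, and define
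\begin{gather*}
X=\{x:\rho_+(x)\notin N_+(D_0,s_0)\}\,,\qquad
A=\{x:\rho_+(x)\in E_+(a_0,s_0)\}\,,\\
B=\Big\{\xi:\rho_-(\xi)\in\bigcup_{j=1}^nE_-(a_1,s_j)\Big\}\,.
\end{gather*}
For small $h$, Proposition \ref{p:holes} shows that $X$ and $A$ satisfy the hypothesis of Proposition \ref{p:up} with $\nu=\nu_0$.

We now bound $\beta$ from below. Let $\ell_j=2^j/\omega_z\in[1/C,R]$, and suppose that $\rho_-(\xi)\notin N_-(D_1,s_j)$. Then $B$ contains an interval of length $\nu_1\ell_j$ lying in $[\xi,\xi+\ell_j]$. At the points $\xi+\eta$ of its middle half,
\[
d(\xi+\eta,\RR\setminus B)\geq\nu_1\ell_j/4\,,\qquad\nu_1\ell_j/4\leq\eta\leq\ell_j\,.
\]
These points contribute at least $\nu_1^2/C$ to $\beta(\xi)$, and any given $\eta$ is used for at most $1+\log_2(4/\nu_1)$ values of $j$. Hence, if $\rho_-(\xi)\notin N_-(D_1,s_j)$ for at least $n/2$ values of $j\in\{1,\dots,n\}$, then $\beta(\xi)\geq c(\nu_1)n$. We fix $n$ so that $c(\nu_1)n\geq L$, and conclude that
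\[
\one_{\{\beta<L\}}(\xi)\leq\frac2n\sum_{j=1}^n\one_{N_-(D_1,s_j)}(\rho_-(\xi))\,.
\]

We apply \eqref{eq:up} to the transform of $u_z$ in the variable $x_1$, and integrate in $x_2$. After adding the squared norm over $\RR\setminus X$ to both sides, we obtain
\[
\begin{split}
\|u_z\|^2\leq{}&\|\one_{N_+(D_0,s_0)}(R_{\hat x_z}z)u_z\|^2
+\frac{2C_0}n\sum_{j=1}^n\|\one_{N_-(D_1,s_j)}(R_{\hat y_z}z)u_z\|^2
+\frac{m_0}4\|u_z\|^2\\
&+C_1\Big(\|\one_{E_+(a_0,s_0)}(R_{\hat x_z}z)u_z\|^2
+\sum_{j=1}^n\|\one_{E_-(a_1,s_j)}(R_{\hat y_z}z)u_z\|^2\Big)\,,
\end{split}
\]
with constants independent of $z$ and $h$. We integrate over $Z_\kappa$ and use \eqref{eq:wt} and Proposition \ref{p:small}. Since $a_0$ and $a_1$ are supported in $\Omega$, the integral of the second line tends to zero. In view of \eqref{eq:mass} and of $\int\|u_z\|^2dm\leq1$,
\[
m_0\leq\frac{2C_*}{\kappa D_0}+\frac{4C_0C_*}{\kappa D_1}+\frac{m_0}4\leq\frac34m_0\,.
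\]
This contradiction proves Theorem \ref{t:3}.\qed

\subsection{Proof of Theorem \ref{t:1}}
If the estimate fails for some $\varepsilon$, there are normalized eigenfunctions $u_j$ with $\|u_j\|_{L^2(U)}\to0$ and $\|Ku_j\|\geq\varepsilon$. Their eigenvalues tend to infinity. Otherwise a subsequence would converge to a nonzero eigenfunction vanishing on $U$, contradicting unique continuation.

A semiclassical measure $\mu$ of this sequence vanishes on $\pi^{-1}(U)$, so by Theorem \ref{t:3} it is carried by $\Sing$. Along the corresponding subsequence $\|Ku_j\|^2\to\int K^2d\mu=0$, a contradiction.\qed

\subsection{Proof of Theorem \ref{t:2}}
If \eqref{eq:ctrl} fails for all $C$ and $h_0$, there is a sequence satisfying \eqref{eq:qm} with $\|u\|_{L^2(U)}\to0$. By Theorem \ref{t:3} its semiclassical measure is carried by $\Sing$. The support is invariant and disjoint from $\pi^{-1}(U)$, so some flat geodesic does not enter $U$. This proves the first statement.

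For the second, suppose that the geodesic of $\rho\in\Sing$ stays at a positive distance from $U$, and that \eqref{eq:ctrl} holds. Put $T=\log^2(1/h)$. Let $b$ be a cutoff at scale $h^{\frac14}$ around $\rho$, equal to one on $B(\rho,h^{\frac14})$. We have $\Lambda_t(\rho)=1+t$ and $|\partial\Lambda_t^{-1}|\lesssim1$, so $\Lambda_t\lesssim1$ on $\supp b$ for $0\leq t\leq3T$. By \eqref{eq:der}, the symbols
\[
b_t=b\circ\exp(-tH_{p^2})\,,\qquad0\leq t\leq T\,,
\]
lie in $\mathcal S$ and are supported within distance $o(1)$ of the orbit of $\rho$. Integration of \eqref{eq:comm} gives
\[
\|e^{itP/h}\Op(b_t)e^{-itP/h}-\Op(b)\|\lesssim h^{\frac12}\,.
\]

Let $v$ be a normalized coherent state at $\rho$, projected to the spectral subspace $|P|\leq\frac14$. Then $\|v\|\to1$ and $\|v-\Op(b)v\|\to0$. It follows that $v(t)=e^{-itP/h}v$ satisfies $\|v(t)\|_{L^2(U)}\to0$, uniformly for $0\leq t\leq T$. For $0\neq\chi\in\CIc((0,1))$ we put
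\[
v_E=\int\chi(t/T)e^{itE/h}v(t)\,dt\,,\qquad
(P-E)v_E=\frac h{iT}\int\chi'(t/T)e^{itE/h}v(t)\,dt\,.
\]
For all real $E$ we have
\[
\|v_E\|\leq C\|v_E\|_{L^2(U)}+C\,\frac{\log(1/h)}h\|(P-E)v_E\|\,.
\]
When $|E|\leq\frac12$ this is \eqref{eq:ctrl} with $h$ replaced by $h(1+E)^{-\frac12}$, and otherwise it follows from the spectral localization of $v$. We square this inequality and integrate in $E$. Plancherel's formula gives
\[
\|\chi\|_{L^2}^2\leq o(1)+C\log^2(1/h)/T^2\longrightarrow0\,,
\]
which is impossible.\qed

\begin{thebibliography}{DJN}
\bibitem[Ha]{Ha} A. Hassell, {\em Ergodic billiards that are not quantum unique ergodic,} with an appendix by the author and L. Hillairet, Ann. of Math. {\bf 171} (2010).
\end{thebibliography}

\end{document}
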